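\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theo}{Theorem}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Rmk}[Theo]{Remark}

\begin{document}
\title{Kolmogorov and Yaglom theorems for critical branching diffusions in unbounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a critical branching Markov process with reversible motion, without assuming that its first moment semigroup has a spectral gap or a square integrable principal eigenfunction. Under one condition on the steady states of the slightly supercritical equation, we show that the probability of survival until time $t$ is asymptotic to one of these steady states, which is selected by a scalar differential equation. We verify the condition for branching Brownian motion with critical drift, killed outside any convex domain of $\R^d$ that contains an open cone and has bounded sections orthogonal to the drift. For this process we obtain the exact asymptotics of the survival probability, including the constant. Conditionally on survival, we also find the limit laws of the size and shape of the population and of the all-time maximum. These results were previously known only on the half-line.

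Keywords: branching diffusion, survival probability, Yaglom limit theorem, Fisher--KPP equation, convex domain

MSC 2020 classification: 60J80, 60J65, 35K57, 35B40
\end{abstract}

\section{Introduction}

This paper is about critical branching processes whose particles move in an unbounded domain. The basic example goes back to Kesten \cite{kesten}. Particles perform Brownian motion with drift $-1$ on $(0,\infty)$, are killed at the origin, and branch at just the rate that balances the killing. Writing $\zeta$ for the extinction time, Maillard and Schweinsberg \cite{ms22} sharpened the bounds of \cite{kesten,bbs14} to
\begin{equation}\label{eq:kesten}
\P_x(\zeta>t)\sim C_{\rm K}\,x\,e^{x-(3\pi^2t/2)^{1/3}},
\end{equation}
which is very different from Kolmogorov's classical decay of order $1/t$. They described the process conditioned on survival in \cite{ms22,ms23}. In \cite[Section 1.2]{ms23} they proposed it as a prototype for critical branching diffusions in unbounded domains, and pointed out that sharp limit theorems for that class are lacking. Our purpose is to prove such theorems when the motion is reversible.

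The general model is the following. Let $\mu$ be a finite measure on a Polish space $E$. We start with one particle at $x\in E$. Particles move independently according to a $\mu$-symmetric right process with generator $\mathcal L$, which may be killed. The motion is irreducible, in the sense that its semigroup on $L^2(\mu)$ is positivity improving. A particle at $y$ branches at rate $\beta(y)$ and is then replaced by $n$ particles at $y$ with probability $p_n(y)$. The mean number of offspring is $m(y)+1$. We assume that $\beta$ and $\beta\sum n^2p_n$ are bounded and that $\beta\sum_{n\ge2}p_n$ is bounded away from zero. The first moment semigroup is $e^{-tH}$, where $H=-\mathcal L-\beta m$ is self-adjoint on $L^2(\mu)$. The process is assumed to be \emph{critical}, meaning that
\[
\inf\operatorname{spec}H=0 .
\]
Zero need not be an eigenvalue. In Kesten's example $\mu(dx)=e^{-2x}dx$, and $H$ has no eigenvalues at all.

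We now fix notation. The set of particles alive at time $t$ is $N(t)$, their positions are $X_i(t)$, and $X(t)=\{X_i(t):i\in N(t)\}$. For measurable $g:E\to[0,1]$, put
\[
u^g(t,x)=1-\E_x\prod_{i\in N(t)}\big(1-g(X_i(t))\big),\qquad u(t,x)=u^1(t,x)=\P_x(\zeta>t).
\]
These functions solve the Fisher--KPP equation
\begin{equation}\label{eq:kpp}
\partial_tu=-Hu-k(u)u,\qquad k(u)=\beta\sum_{n\ge2}p_n\sum_{j=1}^{n-1}\big(1-(1-u)^j\big).
\end{equation}
We suppress the dependence of $k$ on the position, and continue $k$ along its tangent for $u>1$. Then $k$ is concave, $k(0)=0$, and $k_1\le k'\le k_2$ for two positive constants $k_1,k_2$. Set $\bar u=1+1/k_1$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mu)$, and $\|\cdot\|_2$ for the $L^2$ norm with respect to Lebesgue measure. The positive constants $C$ and $c_0$ may change from line to line, and $\Rightarrow$ stands for convergence in law.

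\subsection{Main results}

For $0<\eps\le1$, the slightly supercritical equation
\begin{equation}\label{eq:steady}
H\phi+k(\phi)\phi=\eps\phi
\end{equation}
has a unique solution $\phi_\eps$ with values in $(0,\bar u]$; see Lemma \ref{lem:steady}. For binary branching at a constant rate $\beta$, it is $1+\eps/\beta$ times the probability of surviving forever when the rate is raised to $\beta+\eps$. Define its amplitude and profile by
\[
A(\eps)=\|\phi_\eps\|,\qquad f_\eps=\phi_\eps/A(\eps).
\]
The function $\phi_\eps$ is the ground state of $H_\eps=H+k(\phi_\eps)-\eps$. Let
\[
\rho(\eps)=\inf\{\langle f,H_\eps f\rangle:\|f\|=1,\ f\perp\phi_\eps\},\qquad \kappa(\eps)=A(\eps)/A'(\eps).
\]
The map $\eps\mapsto\phi_\eps$ is differentiable wherever $\rho>0$. One should think of $\rho$ as the rate at which the profile relaxes and of $\kappa$ as the rate at which the amplitude relaxes.

\begin{Theo}\label{th:general}
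Suppose that $\rho>0$ on some interval $(0,\eps_0]$ and that
\begin{equation}\label{H}
\lim_{\eps\to0}\ \big(1+\eps^2\|\partial_\eps f_\eps\|^2\big)\frac{\kappa(\eps)}{\rho(\eps)}=0. \tag{H}
\end{equation}
Define $\eps_t$ and $a_t=A(\eps_t)$, starting from $\eps_0$ at time zero, by the equation
\begin{equation}\label{eq:ode}
\frac{da_t}{dt}=-\eps_ta_t .
\end{equation}
\begin{enumerate}
\item As $t\to\infty$, we have $\|\P_\cdot(\zeta>t)-\phi_{\eps_t}\|=o(a_t)$.
\item Fix $q>0$, and for large $s$ define $s'$ by $a_{s'}=qa_s$. As $s\to\infty$, uniformly in $t\ge0$,
\[
\bigg\|1-\E_\cdot\exp\Big(-q\sum_{i\in N(t)}\phi_{\eps_s}(X_i(t))\Big)-\phi_{\eps_{s'+t}}\bigg\|=o(a_{s'+t}).
\]
\end{enumerate}
\end{Theo}

\begin{Rmk}
Equation \eqref{eq:ode} reads $a'=-aA^{-1}(a)$. Theorem \ref{th:general} thus reduces the spatial process to a process with a single type, for which $a\mapsto aA^{-1}(a)$ plays the part of the branching mechanism. When $E$ is a point, \eqref{eq:ode} is Kolmogorov's backward equation. Condition \eqref{H} is automatic when $H$ has a spectral gap (Proposition \ref{prop:criteria}), but our interest is in processes for which it has none.
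\end{Rmk}

Our remaining results concern Kesten's process in $\R^d$, $d\ge1$, and involve no further hypothesis. Let $D\subset\R^d$ be an open convex set which contains an open cone, and suppose that
\[
D_L=D\cap\{x_1<L\}
\]
is bounded for every $L$. After a translation, $0\in\partial D$ and $D\subset\{x_1>0\}$. Particles perform Brownian motion with drift $-e_1$ and are killed on $\partial D$. The offspring law does not depend on the position, it has finite variance and $m>0$, and $\beta=1/(2m)$. This process is critical, with $\mu(dx)=e^{-2x_1}dx$.

Let $\lambda(L)$ be the principal Dirichlet eigenvalue of $-\frac12\Delta$ in $D_L$, and let $\psi_L$ be the positive eigenfunction with $\|\psi_L\|_2=1$. Define $L_t$ by
\[
\int_0^{L_t}\frac{d\ell}{\lambda(\ell)}=t .
\]
Let $\Gamma$ be the interior of the recession cone $\{y:D+y\subset D\}$, let $\Omega=\Gamma\cap\{y_1<1\}$, and let $\lambda_*$ and $\psi$ be the principal eigenvalue and normalized eigenfunction of $\Omega$. Then
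\[
L_t\sim ct^{1/3},\qquad c=(3\lambda_*)^{1/3}.
\]
Finally, let $\Sigma=\{y\in\R^{d-1}:(1,y)\in\Gamma\}$ be the top face of $\Omega$, and put $\sigma(y)=-\partial_1\psi(1,y)$. For $d=1$, the face is a point of unit mass.

\begin{Theo}\label{th:survival}
For every $\delta>0$, as $t\to\infty$ and uniformly in $x\in D_{(1-\delta)L_t}$,
\begin{equation}\label{eq:main}
\P_x(\zeta>t)\sim C_*\,L_t^{1+d/2}\,e^{x_1-L_t}\,\psi_{L_t}(x),\qquad
C_*=C_0\exp\bigg(-\frac d4-\frac{\int_\Sigma\sigma^2\log\sigma}{\int_\Sigma\sigma^2}\bigg).
\end{equation}
The constant $C_0\in(0,\infty)$ depends only on the offspring law.
\end{Theo}

\begin{Rmk}
The constant $C_0$ is given by \eqref{eq:C0} below. For $d=1$ we recover \eqref{eq:kesten}, with $C_{\rm K}=e^{-1/4}C_0$. If $D=\Gamma$ is a cone, then $L_t=ct^{1/3}$, and separation of variables near the vertex gives $\psi(x/L)\sim L^{-p}h(x)$. Here $h$ is a positive harmonic function in $\Gamma$ that vanishes on the boundary and is homogeneous of degree $p$. So for fixed $x$,
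\[
\P_x(\zeta>t)\sim C_*\,c^{1-p}\,h(x)e^{x_1}\;t^{(1-p)/3}\,e^{-(3\lambda_*t)^{1/3}}.
\]
In the quadrant $\{|x_2|<x_1\}$, for instance, $p=2$ and $\lambda_*=5\pi^2/4$.
\end{Rmk}

The next theorem is the Yaglom limit. A single random variable determines the remaining lifetime, the size of the population and the region that it occupies.

\begin{Theo}\label{th:yaglom}
Fix $x\in D$, and let $S$ satisfy $P(S>r)=e^{-r^3/(3c^2)}$ for $r\ge0$. Under $\P_x(\,\cdot\mid\zeta>t)$, as $t\to\infty$,
\[
\Big(t^{-2/3}(\zeta-t),\ t^{-2/9}\log|N(t)|,\ t^{-2/9}X(t)\Big)\Rightarrow\big((S/c)^3,\ S,\ S\,\overline\Omega\big),
\]
where compact sets carry the Hausdorff metric.
\end{Theo}

Let $M(s)$ be the largest first coordinate of a particle at time $s$. Let $\mathfrak M=\max_sM(s)$, and let $\mathfrak m$ be the first time at which this maximum is attained. The limit law found in \cite{ms23} for the half-line turns out to depend on neither the domain nor the dimension.

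\begin{Theo}\label{th:max}
Fix $x\in D$. Let $R$ have density $2re^{-r^2}$ on $(0,\infty)$, and let $U$ be an independent uniform variable on $[0,1]$. Under $\P_x(\,\cdot\mid\zeta>t)$, as $t\to\infty$,
\[
\Big(L_t^{-1/2}(L_t-\mathfrak M),\ L_t^{1/2}\frac{\mathfrak m}{3t}\Big)\Rightarrow(R,UR).
\]
\end{Theo}

Theorem \ref{th:general} is proved in Section \ref{sec:general}, Theorems \ref{th:survival} and \ref{th:yaglom} in Sections \ref{sec:convex} and \ref{sec:survival}, and Theorem \ref{th:max} in Section \ref{sec:max}.

\subsection{Related work and comments}

The theorems of Kolmogorov and Yaglom were extended to infinite variance by Slack \cite{slack}. Nagaev and Wachtel \cite{nw} treated the boundary case $\alpha=1$, in which the population size has a limit law only after a nonlinear rescaling, as in Theorem \ref{th:yaglom}. For spatial processes, the general theory starts from a Perron--Frobenius assumption on the first moment semigroup; see Hering \cite{hering}, Powell \cite{powell}, Harris, Horton, Kyprianou and Wang \cite{hhkw}, and Horton and Powell \cite{hp}. Foutel-Rodier, Schertzer and Tourniaire \cite{fst} study unbounded domains in which the spine is positive recurrent. They conjecture stable limits of index $\alpha\in(1,2)$ and prove them for a one-dimensional model. In all of these spatial results, the critical operator has a principal eigenfunction that can be normalized. Kesten's process and its analogues in $\R^d$ have none.

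For $d=1$, Theorems \ref{th:survival} and \ref{th:yaglom} are essentially contained in \cite{ms22}, and Theorem \ref{th:max} is contained in \cite{ms23}. Both papers allow more general initial conditions. Their proofs rest on convergence to Neveu's continuous-state branching process, following \cite{bbs13}. We use none of their estimates. For $d\ge2$ we know of no earlier result on the critical survival probability in these domains, even on the logarithmic scale. The exit time from a cone of a single Brownian motion with drift is studied in \cite{gr}.

That the survival probability on the half-line should follow a slowly varying family of stationary profiles was argued nonrigorously by Derrida and Simon \cite{ds}. Theorem \ref{th:general} is a general and exact form of this idea, and may be read as a nonlinear analogue of the adiabatic theorem \cite{kato}. Decay bounds for equations with absorption, in terms of ground state energies that depend on the amplitude, appear in the work of Kondratiev and V\'eron \cite{kv}.

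Reversibility is essential to our proof, and we do not claim that \eqref{H} is necessary. Convex domains that contain no open cone, such as paraboloids, are not covered by Theorems \ref{th:survival}--\ref{th:max}.

\subsection{An auxiliary spine process}\label{sec:spine}

Fix $\eps$ and write $\phi=\phi_\eps$ and $A=A(\eps)$. Since $H_\eps\phi=0$, the operators $g\mapsto\phi^{-1}e^{-sH_\eps}(\phi g)$ form a Markov semigroup. We call the associated process the \emph{spine}. On the half-line it is a softened version of the Brownian taboo process used in \cite{ms23}. It is reversible, and its stationary law and Dirichlet form are
\[
\nu=f_\eps^2\,\mu,\qquad\cE(g,g')=A^{-2}\langle\phi g,H_\eps(\phi g')\rangle,\qquad\cE(g)=\cE(g,g).
\]
In particular $H_\eps\ge0$. With variances taken under $\nu$, the definition of $\rho$ says that
\begin{equation}\label{eq:poincare}
\rho\Var(g)\le\cE(g).
\end{equation}
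As for any Dirichlet form, $\cE(F(g))\le\cE(g)$ if $F$ is $1$-Lipschitz, and $\cE(F(g))\le\cE(g,F(g))$ if $F$ is also nondecreasing. The following criteria for \eqref{H} are phrased in terms of the spine.

\begin{Prop}\label{prop:criteria}
Condition \eqref{H} holds in each of the following cases.
\begin{enumerate}
\item We have $\rho(\eps)/\eps\to\infty$. This is so if $0$ is isolated in the spectrum of $H$.
\item We have $\rho\ge c_0\eps$ and $\kappa=o(\eps)$. Moreover, whenever $\eps\to0$ along a sequence and functions $g$ with $\nu(g^2)=O(1)$ and $\cE(g)=O(\eps)$ tend to zero in $\nu$-probability, we have $\nu(g^2)\to0$.
\end{enumerate}
\end{Prop}

The key to all of our results is the next estimate. It compares an arbitrary solution with the curve $\phi_{\eps_t}$, from above and from below separately.

\begin{Prop}\label{prop:track}
Under the hypotheses of Theorem \ref{th:general}, there are $c_0>0$ and a function $\omega(s)\to0$ with the following property. Let $s$ be large, let $\tilde u$ solve \eqref{eq:kpp} on $[s,\infty)$ with values in $[0,\bar u]$, and put
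\[
y_\pm(t)=a_t^{-2}\,\big\|(\tilde u(t)-\phi_{\eps_t})_\pm\big\|^2 .
\]
Then $y_+(t)\le y_+(s)(\eps_t/\eps_s)^{c_0}+\omega(s)$ for all $t\ge s$. If $y_-(s)<1/4$, then $y_-$ stays below $1/4$ and satisfies the same bound.
\end{Prop}

\subsection{Sketch of the argument}

Started from $\phi_\eps$, the solution of \eqref{eq:kpp} initially decays at rate $\eps$. If its profile relaxes quickly, it should then slide along the family $(\phi_\eps)$. The difficulty is precision. In a convex domain, the nonlinearity acts like an absorbing wall at a level $x_1=L$, and $\eps=\lambda(L)$ has order $L^{-2}$. The process runs for a time of order $L^3$, so the decay rate must be known up to $o(L^{-3})$. At this precision it matters how the amplitude is measured. The $L^2(\mu)$ norm is the right choice, because the resulting error term has mean zero under the stationary law of the spine. The Poincar\'e inequality \eqref{eq:poincare} then absorbs it.

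What remains in a convex domain is an elliptic problem. Away from the wall, $e^{-x_1}\phi_\eps$ is close to a multiple of $\psi_L$. Near a point of the wall it looks like a one-dimensional front, whose slope $b$ is proportional to $\sigma$. Such a front has renormalized energy $\frac14b^2\log b$ plus a multiple of $b^2$. Minimizing the total energy fixes the amplitude and produces the entropy term in \eqref{eq:main}. Theorem \ref{th:yaglom} follows because small initial data in \eqref{eq:kpp} amount to a shift in time. Theorem \ref{th:max} follows by comparing $\lambda(L_t-r\sqrt{L_t})$ with $\eps_{t-s}$.

\section{Proof of Theorem \ref{th:general}}\label{sec:general}

We use standard facts about \eqref{eq:kpp} and about the same equation with $H-\eps$ in place of $H$, for $\eps\le1$. Since $k(\bar u)\ge\beta m+1$, initial data with values in $[0,\bar u]$ give a unique solution with values in $[0,\bar u]$. It depends monotonically and continuously on the data. At positive times it is differentiable in $L^2(\mu)$ and belongs to the domain of $H$; see \cite[Chapter 3]{henry}. Put
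\[
K(u)=\int_0^usk(s)\,ds,\qquad I(f)=\frac12\langle f,(H-\eps)f\rangle+\int K(|f|)\,d\mu,\qquad V=\phi_\eps k'(\phi_\eps).
\]
Note that $k_1u^3/3\le K(u)\le k_2u^3/3$. The existence and uniqueness in the first lemma follow classical lines \cite{bo}.

\begin{Lemma}\label{lem:steady}
Equation \eqref{eq:steady} has exactly one nonzero solution $\phi_\eps$ with values in $[0,\bar u]$. It is positive almost everywhere, it increases with $\eps$, it minimizes $I$, and
\begin{equation}\label{eq:cubic}
k_1\int\phi_\eps^3\,d\mu\le\int k(\phi_\eps)\phi_\eps^2\,d\mu\le\eps A(\eps)^2 .
\end{equation}
In particular $A(\eps)\to0$ as $\eps\to0$. If $\rho(\eps)>0$, then $\phi_\eps$ is differentiable in $L^2(\mu)$ at $\eps$, with $\partial_\eps\phi_\eps=(H_\eps+V)^{-1}\phi_\eps$, and $A'(\eps)>0$.
\end{Lemma}

\begin{proof}
The equation $\partial_tv=-(H-\eps)v-k(v)v$ is the gradient flow of $I$. Its solution started from $\bar u$ decreases to a steady state $\phi$, which dominates all others and increases with $\eps$. Because $H-\eps$ has negative spectrum and bounded functions are dense in the form domain, some $f$ with values in $[0,\bar u]$ has $I(f)<0$. The solution started from $f$ satisfies $-\frac\eps2\|v\|^2\le I(v)\le I(f)$, so it does not tend to zero. By comparison, $\phi\ne0$.

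Every nonzero steady state $\phi'$ is positive, by irreducibility. The symmetry of $H$ gives $\int\phi\phi'(k(\phi)-k(\phi'))\,d\mu=0$, and so $\phi'=\phi$. The minimality follows from
\[
I(f)-I(\phi)=\frac12\langle f,H_\eps f\rangle+\int\int_\phi^{|f|}s\big(k(s)-k(\phi)\big)\,ds\,d\mu\ge0 .
\]
Pairing \eqref{eq:steady} with $\phi$ and using $H\ge0$ gives \eqref{eq:cubic}. H\"older's inequality then yields $A(\eps)\le C\eps$.

Now suppose $\rho(\eps)>0$, and let $\phi'=\phi_{\eps'}$ with $\eps'\ge\eps/2$. Subtracting the two equations gives
\[
(H_\eps+\phi'\tilde k)(\phi'-\phi)=(\eps'-\eps)\phi',
\]
where $\tilde k\in[k_1,k_2]$ is the difference quotient of $k$ between $\phi$ and $\phi'$. The operator on the left is at least $H_\eps+k_1\phi_{\eps/2}$. This is bounded below by a positive constant, since $H_\eps\ge\rho$ on $\phi^\perp$ and $\phi_{\eps/2}$ is bounded and positive. Hence $\phi'\to\phi$ as $\eps'\to\eps$. Then $\phi'\tilde k\to V$ boundedly in measure, so the inverses converge strongly. This gives the derivative, and $AA'=\langle\phi,(H_\eps+V)^{-1}\phi\rangle>0$.
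\end{proof}

It follows that
\begin{equation}\label{eq:T}
T(\eps)=\int_\eps^{\eps_0}\frac{d\log A(r)}{r}
\end{equation}
is a differentiable decreasing bijection from $(0,\eps_0]$ to $[0,\infty)$. Its inverse is $\eps_t$. Thus $\eps_t\to0$ and $d\eps_t/dt=-\eps_t\kappa(\eps_t)$.

Define $\gamma=\kappa\,\partial_\eps\phi_\eps/\phi_\eps$. Then $\gamma\ge0$ and $\nu(\gamma)=1$. Also $\kappa\,\partial_\eps f_\eps=(\gamma-1)f_\eps$, so $\Var(\gamma)=\kappa^2\|\partial_\eps f_\eps\|^2$. Condition \eqref{H} therefore says that
\begin{equation}\label{eq:H2}
\frac\kappa\rho\to0\qquad\text{and}\qquad\delta(\eps):=\frac{\eps^2\Var(\gamma)}{\kappa\rho}\to0 .
\end{equation}
By Lemma \ref{lem:steady}, for all $g$ in the domain of $\cE$,
\begin{equation}\label{eq:gamma}
\cE(\gamma,g)+\nu(V\gamma g)=\kappa\,\nu(g).
\end{equation}
The choices $g=1$ and $g=\gamma$ give
\begin{equation}\label{eq:gamma2}
\nu(V\gamma)=\kappa,\qquad\cE(\gamma)+\nu(V\gamma^2)=\kappa,\qquad\Var(\gamma)\le\kappa/\rho .
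\end{equation}
Applying the Cauchy--Schwarz inequality to the left side of \eqref{eq:gamma}, we get
\begin{equation}\label{eq:mean}
\kappa\,\nu(g)^2\le\cE(g)+\nu(Vg^2).
\end{equation}
Take $g=1$ here. Since $V\le k(\phi_\eps)$ by concavity, \eqref{eq:cubic} shows that
\begin{equation}\label{eq:kappa}
\kappa\le\nu(V)\le\eps .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:criteria}]
In the first case, \eqref{eq:gamma2} and \eqref{eq:kappa} give $\kappa/\rho\le\eps/\rho$ and $\delta\le(\eps/\rho)^2$. If $0$ is isolated in the spectrum of $H$, it is a simple eigenvalue by irreducibility. The min-max principle then shows that $\rho+\eps$ is at least the spectral gap of $H$.

In the second case we must show that $\Var(\gamma)=o(\kappa/\eps)$. We use a truncation familiar from equations with $L^1$ data \cite{bg}. Let $\gamma_0$ be a median of $\gamma$, and let $g_h$ be $\gamma-\gamma_0$ truncated to $[-h,h]$. By \eqref{eq:gamma} and \eqref{eq:gamma2},
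\[
\cE(g_h)\le\cE(\gamma,g_h)=\kappa\nu(g_h)-\nu(V\gamma g_h)\le2h\kappa .
\]
A function with median zero has second moment at most twice its variance. Hence \eqref{eq:poincare} gives $\nu(|\gamma-\gamma_0|\ge h)\le4\kappa/(h\rho)$. Taking for $h$ any fixed multiple of $\sqrt{\kappa/\eps}$, we see that $g=(\gamma-\gamma_0)\sqrt{\eps/\kappa}$ tends to zero in probability. Also $\cE(g)\le\eps$ and $\nu(g^2)\le2\eps/\rho$. The hypothesis gives $\nu(g^2)\to0$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:track}]
All quantities are evaluated at $\eps=\eps_t$. We have $\partial_t\phi=-\eps\gamma\phi$ and $a_t'=-\eps a_t$. Combining \eqref{eq:kpp} and \eqref{eq:steady},
\[
a_t\,\partial_t\Big(\frac{\tilde u-\phi}{a_t}\Big)=-H_\eps(\tilde u-\phi)-\big(k(\tilde u)-k(\phi)\big)\tilde u+\eps(\gamma-1)\phi .
\]
Write $\tilde u=(1+v)\phi$. Let $\tilde v=\max(v,0)$ and $y=y_+$, or else $\tilde v=\min(v,0)$ and $y=y_-$. In both cases $y=\nu(\tilde v^2)$. Pairing the last display with $\phi\tilde v/a_t^2$ gives
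\[
\tfrac12y'=-\cE(v,\tilde v)-\nu\big((k(\tilde u)-k(\phi))(1+v)\tilde v\big)+\eps\,\nu\big((\gamma-1)\tilde v\big).
\]
We have $\cE(v,\tilde v)\ge\cE(\tilde v)$ and $(k(\tilde u)-k(\phi))\tilde v\ge(k_1/k_2)V\tilde v^2$. Since $\gamma-1$ has mean zero, \eqref{eq:poincare} bounds the last term by
\[
\eps\sqrt{\Var(\gamma)\,\cE(\tilde v)/\rho}\le\tfrac12\cE(\tilde v)+\tfrac12\kappa\delta .
\]
Therefore
\begin{equation}\label{eq:diss}
y'\le-c_0\mathcal D+\kappa\delta,\qquad\text{where }\mathcal D=\cE(\tilde v)+\nu\big(V(1+v)\tilde v^2\big).
\end{equation}

We claim that $\kappa y\le C\mathcal D$, provided in the case of $y_-$ that $y_-\le1/4$. For $y_+$, we have $1+v\ge1$ wherever $\tilde v\neq0$. So \eqref{eq:mean} and \eqref{eq:poincare} give
\[
y=\nu(\tilde v)^2+\Var(\tilde v)\le(\kappa^{-1}+\rho^{-1})\mathcal D,
\]
and the claim follows from $\kappa/\rho\to0$. For $y_-$, put $z=-\tilde v\in[0,1]$ and $g=z(1-z)$. Then $\cE(g)\le\cE(z)$ and $g^2\le(1-z)z^2$, so $\kappa\nu(g)^2\le\mathcal D$ by \eqref{eq:mean}. As $\nu(z)\le\sqrt y\le1/2$,
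\[
\tfrac12\nu(z)\le\nu(z)(1-\nu(z))=\nu(g)+\Var(z).
\]
Using $\Var(z)\le1/4$, we obtain $y\le8\nu(g)^2+3\Var(z)\le(8\kappa^{-1}+3\rho^{-1})\mathcal D$. This proves the claim.

Thus \eqref{eq:diss} becomes $y'\le\kappa(\delta-c_0y)$. Put $\omega(s)=c_0^{-1}\sup_{\eps\le\eps_s}\delta(\eps)$, which tends to zero by \eqref{eq:H2}. Once $\omega(s)<1/4$, the function $y_-$ cannot reach $1/4$ from below. Because $d\log\eps_t/dt=-\kappa$, the function $(y(t)-\omega(s))\eps_t^{-c_0}$ is nonincreasing, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
Apply Proposition \ref{prop:track} to $u$, and let first $t$ and then $s$ tend to infinity. This gives $\|(u(t)-\phi_{\eps_t})_+\|=o(a_t)$.

For the other side, fix a large $s$ and let $\tilde u(t)=u(t-s)$. As $\tilde u(s)=1$ and $(\phi-1)_+^2\le\phi^3$, we get $y_-(s)\le\eps_s/k_1<1/4$ from \eqref{eq:cubic}. The proposition may then be restarted at any later time, so $y_-(t)\to0$. In other words, $\|(u(t)-\phi_{\eps_{t+s}})_-\|=o(a_t)$. Finally, $0\le\phi_{\eps_{t+s}}\le\phi_{\eps_t}$ gives
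\[
\|\phi_{\eps_t}-\phi_{\eps_{t+s}}\|^2\le a_t^2-a_{t+s}^2=o(a_t^2),
\]
because $\eps_t\to0$. This proves the first statement.

For the second, let $g=1-\exp(-q\phi_{\eps_s})$. By \eqref{eq:cubic}, $\|g-q\phi_{\eps_s}\|^2\le C\int\phi_{\eps_s}^3\,d\mu=o(a_s^2)$. The derivative of $f_\eps$ with respect to $\log A(\eps)$ has norm $\sqrt{\Var(\gamma)}\le\sqrt{\kappa/\rho}\to0$, so $\|f_{\eps_s}-f_{\eps_{s'}}\|\to0$. Hence $\|g-\phi_{\eps_{s'}}\|=o(a_{s'})$. Now apply Proposition \ref{prop:track} from time $s'$ to $u^g(\cdot-s')$.
\end{proof}

\section{Steady states in a convex domain}\label{sec:convex}

From now on we work in the convex domain $D$. Here $H=-\frac12\Delta+\partial_1-\frac12$. The map $u\mapsto e^{-x_1}u$ is an isometry from $L^2(\mu)$ to $L^2(D)$ which turns $H$ into $-\frac12\Delta$ with Dirichlet boundary conditions. The spectrum of this operator starts at zero, because $D$ contains arbitrarily large balls. By convexity $|x|\le C(1+x_1)$ on $D$, so $\mu$ is finite. Functions are extended by zero outside their domains.

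We begin with some facts about the linear problem. The convex sets $\Omega_L=D_L/L$ contain $\Omega$ and decrease to it. Hence their Dirichlet eigenvalues converge to those of $\Omega$, and
\begin{equation}\label{eq:eigen}
L^2\lambda(L)\to\lambda_*,\qquad\hat\psi_L:=L^{d/2}\psi_L(L\,\cdot)\to\psi\quad\text{in }H^1(\R^d).
\end{equation}
In particular, the spectral gap of $D_L$ is at least $c_0L^{-2}$ for large $L$, and $\|\psi_L-\psi_{L'}\|_2\to0$ as $L\to\infty$ and $L'/L\to1$. The functions $\hat\psi_L$ are uniformly bounded, by the heat kernel bound. Comparison with a multiple of $y_1(1-y_1)$ then gives $\hat\psi_L(y)\le C(1-y_1)$. So $\sigma_L=-\partial_1\hat\psi_L(1,\cdot)$ is uniformly bounded on the top face $\Sigma_L$ of $\Omega_L$. By odd reflection, $\hat\psi_L\to\psi$ in $C^1$ on compact subsets of $\Omega\cup(\{1\}\times\Sigma)$. The function $\sigma$ is bounded and continuous on $\Sigma$, and it is positive by Hopf's lemma.

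The Brunn--Minkowski inequality for the principal eigenvalue \cite{bl} says that its power $-1/2$ is concave under Minkowski combinations of convex sets. It follows that $\lambda(L)^{-1/2}$ is concave in $L$. So $\lambda$ is continuous and strictly decreasing, and by \eqref{eq:eigen} its one-sided derivatives satisfy
\begin{equation}\label{eq:deriv}
\lambda'(L)\sim-2\lambda(L)/L .
\end{equation}

Next we define the energy of a one-dimensional front. Let $\mathcal Y$ be the set of Lipschitz functions on $\R$ that vanish near $+\infty$ and are constant near $-\infty$. For $b\ge0$, and with $z_-=\max(-z,0)$, put
\[
j_b(Y)=\frac14\int Y'(z)^2\,dz-\frac b2Y(0)+\int e^{-2z}K\big(e^z|bz_-+Y(z)|\big)\,dz,\qquad j(b)=\inf_{Y\in\mathcal Y}j_b(Y).
\]
A constant can be tapered to zero over a long interval at arbitrarily small cost. So the infimum is unchanged if $\mathcal Y$ is replaced by $C_c^\infty(\R)$.

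\begin{Lemma}\label{lem:front}
The number $j(1)$ is finite, $j(0)=0$, and $j(b)=b^2\big(j(1)+\frac14\log b\big)$ for $b>0$.
\end{Lemma}

\begin{proof}
Clearly $j(0)=0$ and $j_1(0)<\infty$. We have $|Y(0)|\le\|Y'\|_2+(\int_0^1|Y|^3)^{1/3}$, and the last integral in $j_1(Y)$ is at least $c_0\int_0^1|Y|^3$. Thus $j(1)>-\infty$. Let $W=bz_-+Y$. For all large $n$,
\[
j_b(Y)=\frac14\int_{-n}^\infty W'^2-\frac b2W(-n)+\frac{b^2n}4+\int e^{-2z}K(e^z|W|)\,dz .
\]
Replace $W$ by $e^hW(\cdot+h)$, $b$ by $e^hb$, and $n$ by $n+h$. The right side becomes $e^{2h}(j_b(Y)+b^2h/4)$. This substitution is a bijection between admissible functions, so $j(e^hb)=e^{2h}(j(b)+b^2h/4)$.
\end{proof}

By Lemma \ref{lem:front}, the function $s\mapsto\int_\Sigma j(s\sigma(y))\,dy$ has a unique minimizer on $[0,\infty)$, namely
\[
s_*=\exp\bigg(-4j(1)-\frac12-\frac{\int_\Sigma\sigma^2\log\sigma}{\int_\Sigma\sigma^2}\bigg).
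\]
We set
\begin{equation}\label{eq:C0}
C_0=e^{-4j(1)-1},\qquad\text{so that}\qquad C_*=s_*e^{-(d+2)/4}.
\end{equation}

\begin{Prop}\label{prop:profile}
Let $\eps=\lambda(L)$. As $L\to\infty$,
\begin{equation}\label{eq:profile}
\big\|e^{-x_1}\phi_\eps-s_*L^{1+d/2}e^{-L}\psi_L\big\|_2=o(L^{1+d/2}e^{-L}),\qquad\int\phi_\eps^3\,d\mu=O(L^{d-1}e^{-2L}).
\end{equation}
Moreover, for large $L$ there is $x^0\in D_L$ with $\dist(x^0,\partial D)\ge c_0L$ and $\phi_\eps(x^0)\ge c_0$.
\end{Prop}

\begin{proof}
The proof is a $\Gamma$-convergence argument. We use the coordinates $z=x_1-L$ and $y=(x_2,\dots,x_d)/L$, and write $\phi_\eps=e^zW$. Then $0\le W\le\bar ue^{-z}$. By Lemma \ref{lem:steady}, $W$ minimizes over $H_0^1(D)$ the functional
\[
J(W)=L^{1-d}\int\Big(\frac14|\nabla W|^2-\frac\eps2W^2\Big)dx+\mathcal K(W),\qquad\mathcal K(W)=\iint e^{-2z}K(e^z|W|)\,dz\,dy .
\]

\underline{Step 1: a decomposition.} Let $\Psi=L^{1+d/2}\psi_L$. Then $0\le\Psi\le Cz_-$, and $\Psi\to\sigma(y)z_-$ uniformly on compact subsets of $\Sigma\times\R$. For $s\ge0$ and $Z\in H_0^1(D)$, put $\hat Z=L^{-1/2}Z(L\,\cdot)$, and let $Y(y,z)$ denote $Z$ in the new coordinates. Green's formula in $D_L$ gives
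\begin{equation}\label{eq:J}
J(s\Psi+Z)=Q(\hat Z)-\frac s2\int_{\Sigma_L}\sigma_L(y)Y(y,0)\,dy+\mathcal K(s\Psi+Z),
\end{equation}
where $Q(\hat Z)=\frac14\|\nabla\hat Z\|_2^2-\frac12L^2\eps\|\hat Z\|_2^2$. (The formula is immediate for $Z\in C_c^\infty(D)$, and extends because $\sigma_L$ is bounded.) In Steps 2 and 3, we write the minimizer as $W=s\Psi+Z$ with $Z$ orthogonal to $\Psi$ in $L^2(D)$. Then $s\ge0$, and $0\le Z\le\bar ue^{-z}$ for $z\ge0$. In particular, the $L^2$ norm of $\hat Z$ on the half-space beyond the top face is $O(1/L)$.

\underline{Step 2: a priori bounds.} We claim that $\|\hat Z\|_{H^1}^2\le C(1+Q(\hat Z)_+)$. If not, then along some sequence $\|\hat Z\|_{H^1}\to\infty$ and the functions $F=\hat Z/\|\hat Z\|_{H^1}$ satisfy $\limsup Q(F)\le0$. A subsequence converges weakly in $H^1$ and strongly in $L^2$. The limit $F_\infty$ vanishes outside $\overline\Omega$, so it lies in $H_0^1(\Omega)$. It is orthogonal to $\psi$ and satisfies $\frac12\|\nabla F_\infty\|_2^2\le\lambda_*\|F_\infty\|_2^2$. Hence $F_\infty=0$. But then $\|\nabla F\|_2\to0$, a contradiction.

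Since $J(W)\le J(0)=0$ and $Y(y,0)\le\bar u$, equation \eqref{eq:J} gives $Q(\hat Z)+\mathcal K(W)\le Cs$. Therefore
\begin{equation}\label{eq:apriori}
\|\hat Z\|_{H^1}^2+\mathcal K(W)\le C(1+s).
\end{equation}
Fix a closed cube in $\Sigma$. For $n\ge1$, let $[\,\cdot\,]_n$ denote the average over $y$ in this cube and $z\in[-n-1,-n]$. Since $\iint(\partial_zY)^2\le\|\nabla\hat Z\|_2^2$, for each fixed $n$ and large $L$ we have
\begin{equation}\label{eq:slab}
[W]_n\ge c_0ns-\bar u-C\sqrt{n(1+s)},
\end{equation}
with constants that do not depend on $n$. On the other hand, $[W]_1\le C\mathcal K(W)^{1/3}\le C(1+s)^{1/3}$. It follows that $s$ is bounded. Now \eqref{eq:apriori} gives the second estimate in \eqref{eq:profile}, as well as $\|Z\|_2^2=O(L^{d+1})=o(\|\Psi\|_2^2)$. For the first estimate it remains to show that $s\to s_*$.

\underline{Step 3: lower bound on the energy.} Pass to a subsequence along which $s\to s_\infty$ and $\hat Z$ converges weakly in $H^1$ and strongly in $L^2$, to a limit in $H_0^1(\Omega)$. Fix $n\ge1$ and a compact set $\Sigma'\subset\Sigma$. After rescaling by $L$, the layer $\{|z|\le n\}$ shrinks to a hyperplane. Removing it therefore does not change the weak limit of $\nabla\hat Z$. The limit of $Q$ is nonnegative on $H_0^1(\Omega)$, so weak lower semicontinuity gives
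\[
Q(\hat Z)\ge\frac14\int_{\Sigma'}\int_{-n}^n(\partial_zY)^2\,dz\,dy-o(1).
\]
Hence $J(W)\ge\int_{\Sigma'}j^{L}(y)\,dy-C|\Sigma_L\setminus\Sigma'|-o(1)$, where
\[
j^{L}(y)=\frac14\int_{-n}^n(\partial_zY)^2\,dz-\frac s2\sigma_L(y)Y(y,0)+\int_{-n}^ne^{-2z}K\big(e^z(s\Psi+Y)\big)\,dz .
\]
We claim that, uniformly in $y\in\Sigma'$,
\[
j^L(y)\ge j(s_\infty\sigma(y))-Cn^3e^{-n}-o(1).
\]
This is obvious if the first integral in $j^L(y)$ exceeds a large constant, since $s\sigma_L(y)Y(y,0)$ and $j(s_\infty\sigma(y))$ are bounded. Otherwise $|Y(y,\cdot)|\le C\sqrt n$ on $[-n,n]$. We may then replace $s\Psi$ by $s_\infty\sigma z_-$ and $s\sigma_L$ by $s_\infty\sigma$, with error $o(1)$. Continue $Y(y,\cdot)$ as a constant on $(-\infty,-n]$, and linearly down to zero on $[n,n+1]$. This gives an element of $\mathcal Y$. Because $0\le Y(y,n)\le\bar ue^{-n}$, the extension adds at most $Cn^3e^{-n}$ to the energy, which proves the claim. Letting $n\to\infty$ and $\Sigma'\uparrow\Sigma$, we conclude that
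\begin{equation}\label{eq:liminf}
\liminf J(W)\ge\int_\Sigma j(s_\infty\sigma(y))\,dy .
\end{equation}

\underline{Step 4: upper bound on the energy.} Take any $Y\in C_c^\infty(\Sigma\times\R)$. For large $L$ it defines a function $Z\in C_c^\infty(D)$. The transverse derivatives and the term $\eps Z^2$ contribute $O(L^{-2})$ to \eqref{eq:J}. By dominated convergence,
\[
\limsup J(W)\le\lim J(s_*\Psi+Z)=\int_\Sigma j_{s_*\sigma(y)}(Y(y,\cdot))\,dy .
\]
The infimum of the right side over $Y$ is $\int_\Sigma j(s_*\sigma)$. To see this, cover all but a small part of $\Sigma$ by finitely many small disjoint closed cubes. On each cube, multiply a nearly optimal function of $z$ by a cutoff in $y$, and use the continuity and boundedness of $\sigma$. Comparing with \eqref{eq:liminf}, we get $s_\infty=s_*$.

Finally, as $s_*>0$, inequality \eqref{eq:slab} gives $[W]_n\ge1$ for some fixed large $n$. This provides the point $x^0$.
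\end{proof}

\begin{Prop}\label{prop:H}
The process in $D$ satisfies the hypotheses of Theorem \ref{th:general}.
\end{Prop}

\begin{proof}
We check the second criterion of Proposition \ref{prop:criteria}, with $\eps=\lambda(L)$ and $\phi=\phi_\eps$.

\underline{Step 1.} We show that for each $\delta>0$ there is $c_\delta>0$ such that, for large $L$,
\begin{equation}\label{eq:wall}
\phi(x)\ge c_\delta\qquad\text{whenever }x_1\ge(1+\delta)L\text{ and }\dist(x,\partial D)\ge\delta L .
\end{equation}
We use a moving subsolution, as in \cite{aw}. Let $\mathsf v$ be the orthogonal projection of $e_1$ on the direction of $x-x^0$. Since $|x-x^0|\le C(x_1+L)$ and $x_1^0\le L$, it is a positive multiple of $x-x^0$, and $|e_1-\mathsf v|^2\le1-4\eta$ for some $\eta>0$ depending only on $\delta$ and $D$. Let $B$ be the ball about the origin whose principal eigenvalue for $-\frac12\Delta$ is $\eta$, and let $\chi$ be the eigenfunction. Put
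\[
\underline u(t,y)=c_1e^{(e_1-\mathsf v)\cdot\xi}\chi(\xi),\qquad\xi=y-x^0-t\mathsf v .
\]
Where $\underline u>0$, we have $-H\underline u-\partial_t\underline u=(\frac12-\frac12|e_1-\mathsf v|^2-\eta)\underline u\ge\eta\underline u$. So $\underline u$ is a subsolution of \eqref{eq:kpp} for small $c_1$, while $\phi$ is a supersolution. By Harnack's inequality, $\phi$ is bounded below on $x^0+B$. We may thus choose $c_1$, independently of $x$ and $L$, so that $\underline u(0,\cdot)\le\phi$. By convexity, the support of $\underline u$ stays inside $D$ until its center reaches $x$. The comparison principle gives $\phi(x)\ge c_1\chi(0)$.

\underline{Step 2.} Suppose that $\nu(g^2)=O(1)$ and $\cE(g)=O(\eps)$ along a sequence $L\to\infty$. Let $F$ be the function $ge^{-x_1}f_\eps$, rescaled by $L$ in such a way that $\|F\|_2^2=\nu(g^2)$. Then $F\in H_0^1(D/L)$ and
\begin{equation}\label{eq:form}
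\int\Big(\frac12|\nabla F|^2+L^2k(\phi(L\,\cdot))F^2\Big)=L^2\big(\cE(g)+\eps\nu(g^2)\big)=O(1).
\end{equation}
Hardy's inequality states that $\int F^2/\dist(\cdot,\partial G)^2\le4\int|\nabla F|^2$ for every convex domain $G$ and $F\in H_0^1(G)$; see \cite{davies}. So the integral of $F^2$ within distance $\delta$ of $\partial(D/L)$ is $O(\delta^2)$. By \eqref{eq:wall} and \eqref{eq:form}, its integral over the rest of $\{y_1\ge1+\delta\}$ tends to zero. Hence the functions $F$ are relatively compact in $L^2(\R^d)$, and their limit points lie in $H_0^1(\Omega)$.

\underline{Step 3.} By \eqref{eq:profile}, the function $F$ corresponding to $g=1$ converges to $\psi$. If $\nu(g)=0$ and $\nu(g^2)=1$, then every limit point is orthogonal to $\psi$ and has norm one. So \eqref{eq:form} shows that $\liminf L^2(\rho+\eps)$ is at least the second eigenvalue of $\Omega$. Thus $\rho\ge c_0\eps$ for small $\eps$. By \eqref{eq:kappa} and \eqref{eq:profile},
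\[
\kappa\le k_2A^{-2}\int\phi^3\,d\mu=O(L^{-3})=o(\eps).
\]
Finally, suppose that $g$ is as in Step 2 and tends to zero in $\nu$-probability. As $\psi>0$ on $\Omega$, the functions $F$ tend to zero in measure on $\Omega$. So every limit point vanishes, and $\nu(g^2)\to0$.
\end{proof}

\section{The survival probability and the Yaglom limit}\label{sec:survival}

We first solve \eqref{eq:ode}. By \eqref{eq:profile},
\[
-\log A(\lambda(\ell))=\ell-(1+d/2)\log\ell-\log s_*+o(1).
\]
Insert this in \eqref{eq:T}, and integrate the error term by parts against the increasing function $1/\lambda$. Since $\int_1^Ld\ell/(\ell\lambda(\ell))\sim1/(2\lambda(L))$ by \eqref{eq:eigen}, we get
\begin{equation}\label{eq:TL}
T(\lambda(L))=\int_0^L\frac{d\ell}{\lambda(\ell)}-\frac{(d+2)/4+o(1)}{\lambda(L)}\sim(L/c)^3 .
\end{equation}
Consequently,
\begin{equation}\label{eq:at}
\eps_t=\lambda\Big(L_t+\frac{d+2}4+o(1)\Big)\sim\frac c3t^{-2/3},\qquad a_t\sim C_*L_t^{1+d/2}e^{-L_t},\qquad\|e^{-x_1}f_{\eps_t}-\psi_{L_t}\|_2\to0 .
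\end{equation}

We next pass from $L^2$ estimates to pointwise ones. If $\tilde u$ solves \eqref{eq:kpp}, then $w=e^{-x_1}\tilde u$ solves $\partial_sw=\frac12\Delta w-k(\tilde u)w$. In particular $w$ is subcaloric, and so
\begin{equation}\label{eq:sup}
\tilde u(s+1,x)\le Ce^{x_1}\|\tilde u(s)\| .
\end{equation}
We also need the local comparison theorem of Fabes, Garofalo and Salsa \cite{fgs}. It concerns two positive caloric functions $w_1,w_2$ in a Lipschitz domain, which vanish on the lateral boundary in a parabolic neighborhood of size $Cr$ of a boundary point $(s,z)$. It states that
\[
\frac{w_1(s,x)}{w_2(s,x)}\le C\,\frac{w_1(s+2r^2,z_r)}{w_2(s-2r^2,z_r)}\qquad\text{for }|x-z|<r/C,
\]
where $z_r$ is an interior point whose distances from $z$ and from the boundary are comparable to $r$. Since $D+\Gamma\subset D$, the domain $D$ lies above a globally Lipschitz graph. So the constants are the same at all scales.

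\begin{Lemma}\label{lem:point}
Fix $\delta\in(0,1)$ and a sign $\pm$, and let $L\to\infty$. Suppose that $w\ge0$ solves $\partial_sw=\frac12\Delta w-\mathcal Vw$ in $(0,L^2]\times D_{(1-\delta/3)L}$ and vanishes on $\partial D$, where $\mathcal V\ge0$ and $\sup\mathcal V=o(L^{-2})$. Suppose also that, for some $a=a(L)>0$,
\[
\sup_{0<s\le L^2}\big\|\big(w(s)-ae^{\lambda(L)(L^2-s)}\psi_L\big)_\pm\big\|_2=o(a).
\]
Then $(w(L^2,x)-a\psi_L(x))_\pm=o(a\psi_L(x))$, uniformly in $x\in D_{(1-\delta)L}$.
\end{Lemma}

\begin{proof}
Let $w_0=ae^{\lambda(L)(L^2-s)}\psi_L$. According to the sign, put $F=(w-w_0)_+$ or $F=(e^{-s\sup\mathcal V}w_0-w)_+$. In both cases $F$, extended by zero, is subcaloric in $\{x_1<(1-\delta/3)L\}$, and $\|F(s)\|_2=o(a)$. The mean value inequality gives $F=o(aL^{-d/2})$ uniformly on $[L^2/2,L^2]\times D_{(1-2\delta/3)L}$. Therefore $F\le o(aL^{-d/2})\,w_1$ there. Here $w_1$ is the caloric function in $(L^2/2,\infty)\times D_{(1-2\delta/3)L}$ which equals $0$ on $\partial D$ and $1$ on the rest of the parabolic boundary.

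It suffices to show that $w_1(L^2,x)\le CL^{d/2}\psi_L(x)$ on $D_{(1-\delta)L}$. At points whose distance from $\partial D$ is at least a fixed multiple of $L$, this holds because $w_1\le1$ and $\hat\psi_L\to\psi>0$ locally uniformly. At the remaining points, apply the local comparison theorem to $w_1$ and $w_2=L^{d/2}w_0/a$, with $r$ a small multiple of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:survival}]
Let $L=L_t$. By Theorem \ref{th:general}, Proposition \ref{prop:H} and \eqref{eq:at}, uniformly for $0\le s\le L^2+1$,
\[
\|e^{-x_1}u(t-s)-a_te^{\lambda(L)s}\psi_L\|_2=o(a_t).
\]
By \eqref{eq:sup}, we have $k(u)\le e^{-\delta L/4}$ on $[t-L^2,t]\times D_{(1-\delta/3)L}$. Lemma \ref{lem:point}, with both signs, gives $u(t,x)\sim a_te^{x_1}\psi_L(x)$. Now use \eqref{eq:at}.
\end{proof}

For the rest of the paper, $x$ is fixed and $\Q$ denotes $\P_x(\,\cdot\mid\zeta>t)$. The proof just given also applies to $u^g\le u$, and to one sign at a time. Let $t'=t+(b+o(1))t^{2/3}$, so that $a_{t'}/a_t\to e^{-cb/3}$ by \eqref{eq:at}. We obtain the implication
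\begin{equation}\label{eq:shift}
\sup_{0\le s\le L_t^2}\big\|(u^g(t-s)-\phi_{\eps_{t'-s}})_\pm\big\|=o(a_t)\quad\Longrightarrow\quad\Big(\frac{u^g(t,x)}{u(t,x)}-e^{-cb/3}\Big)_\pm\to0 .
\end{equation}

\begin{Lemma}\label{lem:shift}
Fix $r>0$, let $\ell=rt^{2/9}$, and let $g:D\to[0,1]$ depend on $t$.
\begin{enumerate}
\item If $\|g\|\le e^{-\ell+o(\ell)}$, then $\limsup u^g(t,x)/u(t,x)\le P(S>r)$.
\item If $g(y)\ge e^{y_1-\ell}$ on $\ell B$ for a fixed closed ball $B\subset\Omega$, then $\liminf u^g(t,x)/u(t,x)\ge P(S>r)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\eta>0$ be small, and put $\ell'=(1-\eta)\ell$. For the first part, let $s=T(\lambda(\ell'))$. By \eqref{eq:TL}, $s\sim((1-\eta)r/c)^3t^{2/3}$, and by \eqref{eq:profile}, $\|g\|\le a_s$ for large $t$. So $y_+(s)\le1$ for the solution $u^g(\cdot-s)$. Since $\eps_{t/2}/\eps_s\to0$, Proposition \ref{prop:track} gives the hypothesis of \eqref{eq:shift}, with the plus sign and $t'=t+s$. Let $\eta\to0$, and note that $e^{-cb/3}=P(S>r)$ when $b=(r/c)^3$.

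For the second part we may assume that $w=e^{-y_1}u^g$ starts from $e^{-\ell}\1_{\ell B}$. Then $w\le e^{-\ell}$ at all times, so $k(u^g)\le k_2e^{-\eta\ell}$ on $D_{\ell'}$. Up to time $\tau=\eta\ell^3$, the function $2w$ therefore dominates the solution of the Dirichlet heat equation in $D_{\ell'}$ with the same initial data. For small $\eta$, \eqref{eq:eigen} gives $\int w(0)\psi_{\ell'}\ge c_0\|w(0)\|_2\ge c_0e^{-\ell}$. Moreover, the product of $\tau$ and the spectral gap of $D_{\ell'}$ tends to infinity. Hence
\[
w(\tau)\ge e^{-(1+3\lambda_*\eta)\ell}\big(\psi_{\ell'}+o(1)\big)_+,
\]
where the error is $o(1)$ in $L^2$. Let $\ell''=(1+4\lambda_*\eta)\ell$ and $s=T(\lambda(\ell''))$. Then $a_s\le e^{-(1+3\lambda_*\eta)\ell}$ for large $t$, and so
\[
a_s^{-1}\|(u^g(\tau)-\phi_{\eps_s})_-\|\le\|\psi_{\ell'}-\psi_{\ell''}\|_2+o(1).
\]
This is less than $1/2$ if $\eta$ is small and $t$ is large. Proposition \ref{prop:track} now gives the hypothesis of \eqref{eq:shift}, with the minus sign and $t'=t+s-\tau$. Since $s-\tau=((r/c)^3+O(\eta))t^{2/3}$, we conclude by letting $\eta\to0$.
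\end{proof}

\begin{proof}[Proof of Theorem \ref{th:yaglom}]
Let $S_t=ct^{-2/9}(\zeta-t)^{1/3}$. The event $\{S_t>r\}$ is $\{\zeta>t+\tau\}$, where $\tau=(r/c)^3t^{2/3}$. Its probability is $u^g(t,x)$ with $g=u(\tau)$. So Theorem \ref{th:general} and \eqref{eq:shift} give $S_t\Rightarrow S$ under $\Q$.

Given $g$, mark each particle at time $t$ independently, with probability $g(X_i(t))$. Let $F_g$ be the event that some particle is marked, so that $\Q(F_g)=u^g(t,x)/u(t,x)$. Then $F_g\cup\{S_t>r\}$ has probability $u^{g'}(t,x)$, where $g'=1-(1-g)(1-u(\tau))\le g+u(\tau)$. With $\ell=rt^{2/9}$, we have $\|u(\tau)\|=e^{-\ell+o(\ell)}$. The first part of Lemma \ref{lem:shift} therefore shows that
\begin{equation}\label{eq:marks}
\|g\|\le e^{-\ell+o(\ell)}\quad\Longrightarrow\quad\Q(F_g,\ S_t\le r)\to0 .
\end{equation}
Apply this to $g=e^{-\ell}$ and to $g=\1_{\{y_1\ge\ell\}}$, for $r$ in a fine grid. Up to errors that tend to zero in probability, we get
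\begin{equation}\label{eq:upper}
t^{-2/9}\log|N(t)|\le S_t,\qquad t^{-2/9}M(t)\le S_t .
\end{equation}

Next, $g=e^{-(1-\eta)\ell}$ satisfies the second hypothesis of Lemma \ref{lem:shift}, with a ball $B\subset\Omega\cap\{y_1<\eta\}$. For this $g$, the event $F_g$ has vanishing probability on $\{\log|N(t)|\le(1-2\eta)\ell\}$. So
\[
\liminf\Q\big(t^{-2/9}\log|N(t)|>(1-2\eta)r\big)\ge P(S>r)
\]
for all $r$ and all small $\eta$. Together with \eqref{eq:upper} and $S_t\Rightarrow S$, this forces $t^{-2/9}\log|N(t)|-S_t\to0$ in probability.

Finally, let $y\in\Gamma$, and let $B\subset\Gamma$ be the closed ball about $y$ with a small radius $\eta$. The function $g=\1_{t^{2/9}B}$ satisfies the hypothesis of \eqref{eq:marks} with $r=y_1-\eta$. It satisfies the second hypothesis of Lemma \ref{lem:shift} with $r=y_1+2\eta$. Hence
\[
\limsup\Q(S_t>y_1,\ F_g^c)\le P(y_1-\eta<S\le y_1+2\eta).
\]
As $\eta$ is arbitrary, for each neighborhood of $y$ the probability that $S_t>y_1$ while $t^{-2/9}X(t)$ misses the neighborhood tends to zero. Applying this to a finite net, we find that with high probability every point of $S_t\overline\Omega$ is close to $t^{-2/9}X(t)$. The converse follows from \eqref{eq:upper} and the convergence of $\Omega_L$ to $\Omega$.
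\end{proof}

\section{The all-time maximum}\label{sec:max}

In this section we prove Theorem \ref{th:max}. Put
\[
L=L_t,\qquad\theta=3t/\sqrt L,\qquad\ell(r)=L-r\sqrt L .
\]
We have $\theta\lambda(L)\sim\sqrt L$. By \eqref{eq:deriv} and \eqref{eq:at}, uniformly for bounded $r,v\ge0$,
\begin{equation}\label{eq:scales}
L_{t-\theta v}=\ell(v+o(1)),\qquad\theta\big(\lambda(\ell(r))-\lambda(L)\big)\to2r,\qquad\frac{a_{t-\theta v}}{a_t}\sim e^{\theta v\lambda(L)+v^2}.
\end{equation}
We begin with a linear estimate.

\begin{Lemma}\label{lem:blocks}
Let $\varrho$ be a positive step function on $[0,n]$. Let $w\ge0$ solve the backward heat equation $\partial_sw+\frac12\Delta w=0$ for $0\le s\le\theta n$, in the domain $D_{\ell(\varrho(s/\theta))}$ with Dirichlet boundary conditions. Suppose that its terminal data are $a_{t-\theta n}(\psi_L+o(1))$ in $L^2$. Then
\[
e^{x_1}w(0,x)\sim u(t,x)\exp\Big(n^2-2\int_0^n\varrho(v)\,dv\Big).
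\]
\end{Lemma}

\begin{proof}
On an interval of length $\tau$ on which $\varrho=r$, the evolution has operator norm $e^{-\lambda(\ell(r))\tau}$, and $\psi_{\ell(r)}=\psi_L+o(1)$ is its principal eigenfunction. So it maps $\psi_L+o(1)$ to $e^{-\lambda(\ell(r))\tau}(\psi_L+o(1))$. There are finitely many such intervals. Multiply their contributions using \eqref{eq:scales}, and apply Lemma \ref{lem:point} to the times $s\le L^2$.
\end{proof}

Fix $y>0$. For $r,r'>0$, let $G(r,r')$ be the event that $M(s)<\ell(r)$ for all $s\le\theta y$ and $M(s)<\ell(r')$ for all $s>\theta y$. Define
\[
\varrho_{r,r'}(v)=\begin{cases}\max(r,\,r'-y+v)&\text{if }v\le y,\\ r'&\text{if }v>y,\end{cases}\qquad\Theta(r,r')=2\int_0^\infty(\varrho_{r,r'}(v)-v)_+\,dv .
\]

\begin{Lemma}\label{lem:barrier}
We have $\limsup\Q(G(r,r))\le e^{-r^2}$ and $\liminf\Q(G(r,r'))\ge e^{-\Theta(r,r')}$.
\end{Lemma}

\begin{proof}
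On $G(r,r)\cap\{\zeta>t\}$, some particle stays in $D_{\ell(r)}$ until time $\theta r$ and has a descendant alive at time $t$. The expected number of such particles is $e^{x_1}w(0,x)$, where $w$ is as in Lemma \ref{lem:blocks}, with $n=r$, $\varrho=r$ and terminal data $e^{-x_1}u(t-\theta r)$. This gives the upper bound.

For the lower bound, consider a particle at $z$ at time $s=\theta v$. Let $q_0(s,z)$ be the probability that it or a descendant violates the constraints defining $G(r,r')$. Let $q(s,z)$ be the probability that this does not happen and that a descendant is alive at time $t$. Below the barrier, $q_0$ and $q_0+q$ both solve \eqref{eq:kpp} in reversed time. So $e^{-z_1}q$ solves the backward heat equation with a killing rate between $0$ and $2k_2(q_0+q)$. We now bound this rate, uniformly for bounded $v$.

By \eqref{eq:sup} and \eqref{eq:scales}, $q\le u(t-s,z)\le\exp(z_1-\ell(v)+o(\sqrt L))$. The sum over all particles of the exponential of the first coordinate is a supermartingale, so $\P_z(\mathfrak M\ge\ell)\le e^{z_1-\ell}$ for every $\ell$. Hence $q_0\le e^{z_1-\ell(r')}$ for $v>y$. For $v\le y$ we get
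\[
q_0(s,z)\le e^{z_1-\ell(r)}+u^g(\theta(y-v),z),\qquad g(z)=\min(1,e^{z_1-\ell(r')}).
\]
We have $\|g\|=e^{-\ell(r')+O(\log L)}$. Choose $t_0$ with $a_{t_0}=\|g\|$, so that $t_0\sim t$. Proposition \ref{prop:track}, started at time $t_0$, gives $\|u^g(\tau)\|\le3a_{t_0+\tau}$ for all $\tau\ge0$. By \eqref{eq:sup} and $\theta\eps_{t}\sim\sqrt L$,
\[
u^g(\theta(y-v),z)\le\exp\big(z_1-\ell(r'-y+v)+o(\sqrt L)\big).
\]
(For times less than one, use $u^g\le e^{z_1-\ell(r')}$ instead.) Altogether,
\begin{equation}\label{eq:killing}
q_0+q\le\exp\big(z_1-\ell(\max(\varrho_{r,r'}(v),v))+o(\sqrt L)\big).
\end{equation}

Fix $n>\max(r,r',y)$ and $\eta>0$, and let $\varrho\ge\max(\varrho_{r,r'}(v),v)+\eta$ be a step function on $[0,n]$. By \eqref{eq:killing}, the killing rate in the domain $D_{\ell(\varrho(s/\theta))}$ is at most $e^{-\eta\sqrt L/2}$. Its effect over a time $\theta n$ is a factor $1-o(1)$. At time $\theta n$,
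\[
e^{-z_1}q\ge\big(e^{-z_1}u(t-\theta n)-e^{-\ell(r')}\big)_+ .
\]
Since $n>r'$, the right side equals $a_{t-\theta n}(\psi_L+o(1))$ in $L^2(D_L)$. The comparison principle and Lemma \ref{lem:blocks} give
\[
\liminf\Q(G(r,r'))=\liminf\frac{q(0,x)}{u(t,x)}\ge\exp\Big(n^2-2\int_0^n\varrho\Big).
\]
The supremum of the right side over $\eta$ and $\varrho$ is $e^{-\Theta(r,r')}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:max}]
Let $R_t=L^{-1/2}(L-\mathfrak M)$ and $r,\eta>0$. On the event $G(r,r+\eta)\setminus G(r+\eta,r+\eta)$, we have $R_t\in(r,r+\eta]$ and $\mathfrak m\le\theta y$. On the event $G(r+\eta,r)\setminus G(r+\eta,r+\eta)$, we have $R_t\in(r,r+\eta]$ and $\mathfrak m>\theta y$. Uniformly for bounded $r$,
\begin{align*}
\Theta(r,r+\eta)&=(r+\eta)^2-2\eta\min(r,y)+O(\eta^2),\\
\Theta(r+\eta,r)&=(r+\eta)^2-2\eta(r-y)_++O(\eta^2).
\end{align*}
So Lemma \ref{lem:barrier} gives
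\begin{align*}
\liminf\Q\big(R_t\in(r,r+\eta],\ \mathfrak m\le\theta y\big)&\ge2\eta\min(r,y)e^{-r^2}-O(\eta^2),\\
\liminf\Q\big(R_t\in(r,r+\eta],\ \mathfrak m>\theta y\big)&\ge2\eta(r-y)_+e^{-r^2}-O(\eta^2).
\end{align*}
The pair $(R,UR)$ has density $2e^{-r^2}$ on $\{0<v<r\}$. Sum the last two bounds over a grid and let $\eta\to0$. For every interval $\mathcal I\subset(0,\infty)$, we obtain
\[
\liminf\Q(R_t\in\mathcal I,\ \mathfrak m/\theta\le y)\ge P(R\in\mathcal I,\ UR\le y),
\]
and likewise with $>y$ in place of $\le y$. When $\mathcal I$ runs over $(0,r]$ and $(r,\infty)$, the four lower bounds add up to one. Each of them is therefore a limit, and $(R_t,\mathfrak m/\theta)\Rightarrow(R,UR)$.
\end{proof}

\end{document}
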